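\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\tg}{\tilde g}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Scattering rigidity at infinity]{Scattering rigidity\\ for asymptotically flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether an asymptotically flat metric in dimension $n\geq 3$ is determined by the way it scatters geodesics. The metric may contain a term of order $1/|x|$. The angular momentum of a geodesic then typically diverges logarithmically, and subtracting the divergence gives a scattering map on the space of oriented lines. Under the usual parity condition on this term, we show that the scattering map at large impact parameter determines the metric up to isometry outside a compact set. If the metric has a strictly convex exhaustion function, then the full scattering map determines it everywhere. No travel times are used, and conjugate points are allowed. For short-range and asymptotically Schwarzschild metrics the outgoing directions alone suffice.
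\end{abstract}

\maketitle

\section{Introduction and Main Results}

The problem of recovering a Riemannian metric from the geodesics that cross it goes back to the work of Herglotz on seismic rays \cite{Her}. For compact manifolds with boundary it developed into the boundary and lens rigidity problems \cite{Mic,Gro,PU}. In dimension at least three, Stefanov, Uhlmann and Vasy proved lens rigidity whenever the manifold carries a strictly convex function \cite{SUV}. In a scattering experiment, however, or in the bending of light by a star, there is no boundary. The field extends to infinity and one observes only the asymptotes of the trajectories.

In this paper we treat the rigidity problem in that setting. Write $r=|x|$ and $\omega=x/r$ for $x\in\R^n$, and let $S^m$ be the class of smooth functions near infinity with $\partial^\alpha u=O(r^{m-|\alpha|})$ for all $\alpha$. We call a metric $g$ \emph{asymptotically flat} if
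\begin{equation}\label{eq:AF}
g_{ij}=\delta_{ij}+r^{-1}a_{ij}(\omega)+S^{-1-\ve}
\end{equation}
for some $\ve\in(0,1)$ and some smooth $a$, and \emph{short-range} if $a=0$. The question is whether the map from incoming to outgoing asymptotes of geodesics determines $g$.

For metrics that are smooth on the radial compactification and have $a(\omega,\omega)=0$, this inverse problem was formulated by Guillarmou, Lassas and Tzou \cite{GLT}, within the larger class of asymptotically conic metrics. They proved deformation rigidity in negative curvature and, under conditions on the cross-section, recovery of the Taylor series at infinity; compare \cite{JSB} for quantum scattering. Guillarmou, Mazzucchelli and Tzou \cite{GMT} recovered the Taylor series when one metric is Euclidean and the other decays to order greater than two. They also showed that every nonflat metric of the latter kind has conjugate points, which rules out the usual energy identities. The linearized problem was solved near infinity by Vasy and Zachos \cite{VZ} and by Jia and Vasy \cite{JV}, for functions and tensors with decay of exponential type. The nonlinear uniqueness theorems that we know of need an exact model outside a compact set. This is so for metrics (see, e.g., \cite{Nic}), and also for classical potential scattering at fixed energy, where compact support or spherical symmetry near infinity is assumed \cite{Nov,Jol}. For the asymptotically hyperbolic analogue see \cite{GGSU,HM}.

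There are two difficulties. First, the asymptotes need not exist. If
\begin{equation}\label{eq:kappa}
\kappa(\omega)=\tfrac12a_{ij}(\omega)\omega^i\omega^j
\end{equation}
is not constant, the angular momentum of a geodesic grows like $(\log r)\,d\kappa$. Curry and Nandi \cite{CN} met the same singularity on conformally compact manifolds, where it comes from the gradient of the curvature at infinity. Their idea was to subtract the logarithm from the tangential momentum. The resulting system is merely continuous in the normal variable but smooth in all others, so geodesics can be launched from infinity with smooth dependence on their data. We use this idea both to define the scattering map and to construct the coordinates in which two metrics can be compared. The second difficulty is to pass from agreement to infinite order at infinity to actual equality. For this we prove a unique continuation theorem.

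\subsection{Main Results}

We write the covector of a unit-speed geodesic as $\xi=p\,dr+\eta$, where $\eta\in T^*_\omega\Sph\cong\omega^\perp$. We say that the geodesic \emph{escapes} if it is unbounded as $t\to\infty$.

\begin{proposition}\label{prop:asymptotes}
Let $g$ be asymptotically flat. Along every escaping geodesic the limits
\[
\theta=\lim_{t\to\infty}\omega,\qquad \zeta_\infty=\lim_{t\to\infty}\big(\eta-(\log r)\,d\kappa\big)
\]
exist. Each $(\theta,\zeta_\infty)\in T^*\Sph$ arises from exactly one geodesic, up to translation of $t$, and this geodesic depends smoothly on $(\theta,\zeta_\infty)$.
\end{proposition}

Let $\cL=\{(\theta,z):|\theta|=1,\ z\perp\theta\}$ be the space of oriented lines $z+\R\theta$. The \emph{outgoing asymptote} of the geodesic is the line $(\theta,-\zeta_\infty)$. Its \emph{incoming asymptote} is the outgoing asymptote of the reversed geodesic, with the opposite orientation. The \emph{scattering map}
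\[
\cS_g(\theta_-,z_-)=(\theta_+,z_+)
\]
sends incoming to outgoing asymptotes. It is defined at least for large $|z_-|$, and it is the identity for the Euclidean metric. We call its first component $\theta_+$ the \emph{deflection map}. Our first theorem concerns the metric near infinity.

\begin{theorem}\label{thm:local}
Let $n\geq3$, and let $g$ and $\tg$ be asymptotically flat metrics whose coefficients in \eqref{eq:AF} are such that $\tilde a-a$ is even in $\omega$. If $\cS_g=\cS_{\tg}$ for all sufficiently large $|z|$, then there is a diffeomorphism $\psi(x)=x+O(\log r)$ between neighborhoods of infinity such that $\psi^*\tg=g$.
\end{theorem}

The parity hypothesis is vacuous for short-range metrics. It also holds when both $a$ and $\tilde a$ are even, which is the standard condition of Regge and Teitelboim \cite{RT}. Combining Theorem \ref{thm:local} with \cite{SUV} we obtain global rigidity.

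\begin{theorem}\label{thm:global}
Let $n\geq3$, and let $g$ and $\tg$ be asymptotically flat metrics on $\R^n$ with $\tilde a-a$ even. Suppose that $\R^n$ has a smooth exhaustion function with positive definite $g$-Hessian. If $\cS_g=\cS_{\tg}$ on $\cL$, then $\psi^*\tg=g$ for a diffeomorphism $\psi$ of $\R^n$.
\end{theorem}

No convexity is required of $\tg$. The hypothesis on $g$ holds, with the function $|x|^2$, whenever $|g-\delta|+|x||\partial g|$ is everywhere smaller than a dimensional constant. In the most familiar cases half of the data is enough.

\begin{theorem}\label{thm:deflection}
If $\tilde a-a$ is a constant multiple of $\delta$, then Theorems \ref{thm:local} and \ref{thm:global} hold with deflection maps in place of scattering maps.
\end{theorem}

These theorems follow from a statement that allows arbitrarily slow power decay. We say that $g$ is in \emph{normal form of order} $\tau\in(0,1)$ if $g-\delta\in S^{-\tau}$ and $g_{ij}x^j=x^i$, so that $g=dr^2+r^2h_r$. For such a metric the asymptotes are simply the limits, as $t\to\pm\infty$, of the line through $\gamma(t)$ with direction $\xi(t)/|\xi(t)|$.

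\begin{theorem}\label{thm:normal}
Let $n\geq 3$, let $g$ and $\tg$ be in normal form of order $\tau$, and put $f=\tg^{-1}-g^{-1}$. Suppose that their deflection maps agree for large $|z|$. Then
\begin{itemize}
\item[(i)] $f=r^{-1}f_1(\omega)+S^{-\sigma}$ for some $\sigma>1$ and some smooth $f_1$;
\item[(ii)] if $f_1=0$, then $\tg=g$ outside a compact set;
\item[(iii)] if $f_1$ is even and the scattering maps agree for large $|z|$, then $\tg=g$ outside a compact set after a substitution $r\mapsto r+c$ in $\tg$.
\end{itemize}
\end{theorem}

\begin{remark}
Apart from \cite{CN}, the proof uses the following known ideas. Restricting an X-ray transform to planes that miss a ball is classical \cite{Hel}, as is the Saint-Venant operator \cite{Sh}. Absorbing a quadratic remainder by interpolation comes from Stefanov and Uhlmann \cite{SU04,SU09}. The use of nearly tangent geodesics with an exponential weight is due to Uhlmann and Vasy \cite{UV}, the weighted solenoidal gauge to \cite{SUV18}, and the semiclassical scaling to Vasy \cite{Va}. We combine these in an iteration on the exponent of the weight $r^\lambda$, which tolerates losses both of derivatives and of powers of $\lambda$.
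\end{remark}

\subsection{Two Families of Examples}

Consider first the metrics equal to $(1+2r^{-1}(m+c\,\omega_n^2))\delta$ modulo $S^{-1-\ve}$. Here $\kappa=m+c\,\omega_n^2$. For $c\neq0$ the angular momentum diverges unless the limiting direction is polar or equatorial. Theorem \ref{thm:local} applies to any two of these metrics. When $c=0$ and $n=3$ the family contains the optical metric of every static, asymptotically Schwarzschild spacetime, and the geodesics of the optical metric are the spatial paths of light. By Theorem \ref{thm:deflection}, the bending of distant rays determines the optical metric near infinity. For weak fields the bending of all rays determines it everywhere.

The second family explains the parity hypothesis. Let $\chi$ be odd, nonlinear and positively homogeneous of degree one, and let $g$ be the pullback of $\delta$ by $x\mapsto x+\nabla\chi(x)$. Then $g$ is in normal form, and $a=2r\,\partial^2\chi$ is odd and nonzero. Since $\nabla\chi$ is even, the two asymptotes of a line are displaced equally, so $\cS_g$ is the identity. Thus evenness cannot be dropped from Theorem \ref{thm:normal}(iii). These metrics are flat, and we do not know whether it can be dropped from Theorem \ref{thm:local}.

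\subsection*{Outline of the Paper}
In Section \ref{sec:flow} we extend the cogeodesic flow to infinity, construct normal coordinates, and compare the scattering maps of two metrics. Section \ref{sec:proofs} contains the proofs of the theorems. The linear estimate needed there is proved in Appendix \ref{app}.

\section{The cogeodesic flow near infinity}\label{sec:flow}

\subsection{Preliminary observations}

We write $A\lesssim B$ for $A\leq CB$, and $\la s\ra=(1+|s|^2)^{1/2}$. For a function of $r$ and of parameters in a compact set, membership in $S^m$ refers to all derivatives by $r\partial_r$ and the parameters. On a fixed bounded Lipschitz domain one has
\begin{equation}\label{eq:interp}
\|u\|_{C^k}\lesssim\|u\|_{C^0}^{1-k/N}\|u\|_{C^N}^{k/N}.
\end{equation}
Applying this on the dilates of an annulus gives
\begin{equation}\label{eq:interp2}
u\in S^m\ \text{ and }\ u=O(r^{m'})\quad\Longrightarrow\quad u\in S^{m''}\text{ for all }m''>m'.
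\end{equation}

Let $g$ satisfy \eqref{eq:AF}. The Cartesian components of $\xi=p\,dr+\eta$ are $p\omega+\mu$ with $\mu=\eta/r$, and $x\wedge\xi=\omega\wedge\eta$. For $r$ large and $|\mu|\leq\frac12$, the positive solution $p$ of $|\xi|_g=1$ is
\begin{equation}\label{eq:P}
P=\sqrt{1-|\mu|^2}+r^{-1}P_1(\omega,\mu)+S^{-1-\ve}.
\end{equation}
Here $P_1=\kappa+b\cdot\mu+O(|\mu|^2)$ is smooth, and $b(\omega)$ is the tangential part of the vector $a(\omega)\omega$. In this region the geodesics are the characteristics of the form $P\,dr+\eta\cdot d\omega$, which restricts to arclength along each of them.

\subsection{Extending the flow to infinity}

The term $\kappa/r$ in $P$ is not integrable in $r$. Following \cite{CN}, we set
\[
\zeta=\eta-(\log r)\,d\kappa,\qquad K=P-1-\kappa/r.
\]
Then
\begin{equation}\label{eq:form}
P\,dr+\eta\cdot d\omega=K\,dr+\zeta\cdot d\omega+d(r+\kappa\log r).
\end{equation}
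Regarding $K$ as a function of $(r,\omega,\zeta)$, the geodesic equations in canonical coordinates on $T^*\Sph$ become
\begin{equation}\label{eq:system}
\frac{d\omega}{dr}=-\partial_\zeta K,\qquad \frac{d\zeta}{dr}=\partial_\omega K.
\end{equation}
For bounded $\zeta$, \eqref{eq:P} gives
\begin{equation}\label{eq:K}
K\in S^{-1-\ve},\qquad -\partial_\zeta K=r^{-2}\big(\zeta+(\log r)\nabla\kappa-b\big)+S^{-2-\ve},
\end{equation}
where $\nabla\kappa$ is the gradient on the unit sphere.

\begin{proof}[Proof of Proposition \ref{prop:asymptotes}]
The function $r^2$ is uniformly convex near infinity, so along an escaping geodesic $r$ is eventually increasing and comparable to $t$. Hamilton's equations give $\frac{d}{dt}(x\wedge\xi)=O(1/r)$. Hence $\eta$ and $\zeta$ are $O(\log r)$, and \eqref{eq:system} eventually applies. For $\zeta$ of this size the right-hand sides are still $O(r^{-1-\ve})$. Therefore $\omega$ and $\zeta$ converge.

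In the time variable $r^{-\ve/2}$, the right-hand side of \eqref{eq:system} and all of its $(\omega,\zeta)$-derivatives extend continuously to time zero. Such a system has unique local solutions, and all their derivatives with respect to the initial point are continuous \cite[Theorem A.1]{CN}. This gives the remaining assertions.
\end{proof}

Differentiating \eqref{eq:system} and integrating from infinity, we see that $\omega-\theta$ and $\zeta-\zeta_\infty$ belong to $S^{-\ve}$ as functions of $(r,\theta,\zeta_\infty)$. Also, \eqref{eq:system} is Hamiltonian and $d\zeta\wedge d\omega=d\eta\wedge d\omega$ at fixed $r$. Consequently $\cS_g$ is a symplectomorphism between open subsets of $\cL$, where $\cL$ carries the form $d\beta$ with $\beta=\theta\cdot dz$.

\subsection{Normal coordinates at infinity}

The geodesics launched with $\zeta_\infty=0$ provide a normal form. When $\kappa=0$ and the metric is smooth at infinity, compare \cite{JSB,GLT}. Put
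\[
V_a=b-\nabla\kappa-(\kappa\omega+\nabla\kappa)\log r,\qquad E_a=r^{-1}a+\partial V_a+(\partial V_a)^T.
\]
The tensor $E_a$ is linear in $a$. If $a$ is even, then $V_a$ is odd and $E_a$ is even. For a constant $c$ one computes
\begin{equation}\label{eq:Ec}
E_{c\delta}=c\,r^{-1}(1-\log r)(\delta-\omega\otimes\omega).
\end{equation}

\begin{proposition}\label{prop:normal}
There is a diffeomorphism $\Psi=x+V_a+S^{-\ve}$ between neighborhoods of infinity such that $\Psi^*g$ is in normal form of every order $\tau<1$ and
\[
(\Psi^*g)^{-1}=\delta-E_a+S^{-1-\ve}.
\]
Corresponding geodesics of $g$ and $\Psi^*g$ have the same asymptotes.
\end{proposition}

\begin{proof}
Let $(\omega,\zeta)(r,\theta)$ be the solution of \eqref{eq:system} with limit $(\theta,0)$. By \eqref{eq:K},
\[
\omega=\theta-r^{-1}\big((1+\log r)\nabla\kappa(\theta)-b(\theta)\big)+S^{-1-\ve}.
\]
By \eqref{eq:form}, this geodesic has an arclength parameter $\rho=r+\kappa(\omega)\log r+S^{-\ve}$. Thus $r=\rho-\kappa(\theta)\log\rho+S^{-\ve}$. The map $\Psi(\rho\theta)=r\omega$ therefore has the stated expansion. It follows that $\Psi$ is a diffeomorphism near infinity and that $\Psi^*g=\delta+E_a+S^{-1-\ve}$.

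On this family of geodesics, the form $\xi\cdot dx-d\rho$ annihilates the flow direction and is invariant under the flow. By \eqref{eq:form} its $d\theta$-components tend to zero as $r\to\infty$, so it vanishes. Hence $|d\rho|_g=1$ and the curves $\theta=\mathrm{const}$ are the gradient lines of $\rho$. This is the normal form.

Along an arbitrary escaping geodesic, \eqref{eq:form} gives
\[
\xi-d\rho=O(1/r)\,dr+(\zeta_\infty+o(1))\cdot d\omega.
\]
At fixed $\rho$ we have $\partial_\theta r=O(\log r)$ and $\partial_\theta\omega=\mathrm{Id}+o(1)$. So in the new coordinates the tangential momentum tends to $\zeta_\infty$, while $\xi\to\theta$ and $x\wedge\xi\to\theta\wedge\zeta_\infty$. The line through $x$ with direction $\xi/|\xi|$ thus tends to $(\theta,-\zeta_\infty)$.
\end{proof}

\subsection{Comparing distant geodesics}\label{sec:compare}

We parametrize pairs $(x,\theta)\in\R^n\times\Sph$ by $(s,\ell)\in\R\times\cL$, where $\ell=(\theta,z)$ and $x=z+s\theta$. Let $\alpha_0=\theta\cdot dx=ds+\beta$. If $F(x,\theta)$ is the $g$-length of the covector $\theta$, then the cogeodesic flow is the Reeb flow of $\alpha_0/F$. For any positive function $F$ this Reeb flow is
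\begin{equation}\label{eq:reeb}
\dot\ell=J(d_\ell F-F_s\beta),\qquad \dot s=F-\beta(\dot\ell),
\end{equation}
where $J$ is defined by $\iota_{J\nu}d\beta=-\nu$. The $\theta$-component of $J\,d\varphi$ is $-\nabla_z\varphi$. Differences of points of $\cL$ are taken in $\R^{2n}$.

\begin{lemma}\label{lem:reeb}
Let $U'\Subset U\Subset\cL$ be open. Suppose that $|\partial^\alpha(F-1)|\leq C_\alpha\epsilon\la s\ra^{-2}$ on $\R\times U$ for all $\alpha$, with $\epsilon$ small. For $\ell\in U'$ let $\Phi(t,\ell)$ be the unique solution of \eqref{eq:reeb} with $\Phi(t,\ell)-(t,\ell)\to0$ as $t\to-\infty$. Let $\cS_F(\ell)$ be the limit of its $\cL$-component as $t\to+\infty$. Then
\begin{itemize}
\item[(i)] $\Phi-\mathrm{id}$ and $\cS_F-\mathrm{id}$ are $O(\epsilon)$ in every $C^k$, we have $\Phi^*(\alpha_0/F)=\alpha_0$, and $\cS_F$ is injective and symplectic;
\item[(ii)] with $q(\ell)=\sup_s\la s\ra^2\sum_{|\alpha|\leq2}|\partial^\alpha(F-1)(s,\ell)|$,
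\[
\cS_F(\ell)=\ell+J\,d_\ell\int_\R(F-1)(s,\ell)\,ds+O\big(q(\ell)^2\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The functions $\dot s-1$ and $\dot\ell$ given by \eqref{eq:reeb} are $O(\epsilon\la s\ra^{-2})$ with all derivatives. Picard iteration from either end and Gronwall's inequality give existence, uniqueness, injectivity and the $C^k$ bounds. They also show that $\Phi-\mathrm{id}$ converges in $C^1$ as $t\to\pm\infty$. The form $\Phi^*(\alpha_0/F)$ is invariant under translation of $t$. Letting $t\to-\infty$ shows that it equals $\alpha_0$. Letting $t\to+\infty$ shows that $\cS_F^*\beta-\beta$ is exact.

For (ii), write the orbit as a solution of $d\ell/ds=Y(s,\ell(s))$, and put $q=q(\ell)$ for the incoming value $\ell$. At the fixed point $\ell$ we have
\[
Y=J(d_\ell F-F_s\beta)+O(q^2\la s\ra^{-2}),\qquad |Y|+|\partial_\ell Y|\lesssim q\la s\ra^{-2}.
\]
Everywhere, $|\partial_\ell Y|+|\partial_\ell^2Y|\lesssim\la s\ra^{-2}$. Gronwall's inequality gives $|\ell(s)-\ell|\lesssim q$. Taylor's formula then gives $Y(s,\ell(s))=Y(s,\ell)+O(q^2\la s\ra^{-2})$. Now integrate in $s$, using $\int F_s\,ds=0$.
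\end{proof}

Let $g$ and $\tg$ be in normal form of order $\tau$ and let $f=\tg^{-1}-g^{-1}$. Write
\[
|f|_k=\sum_{|\alpha|\leq k}r^{|\alpha|}|\partial^\alpha f|,\qquad I_gf=\int_\R f(\xi,\xi)\,dt,
\]
the integral being taken along unit-speed $g$-geodesics. We denote the Euclidean transform by $I_0$. To study impact parameters of size $R$ we dilate: $g_R$, $\tg_R$ and $f_R$ are obtained by evaluating the components at $Rx$.

Call a symmetric tensor $k$ \emph{tangential} if $k(x)x=0$. For such a tensor,
\begin{equation}\label{eq:tangential}
k(\theta,\theta)=s^{-2}k(z,z)\qquad\text{at }x=z+s\theta.
\end{equation}
This applies to $g^{-1}-\delta$, to $\tg^{-1}-\delta$ and to $f$. Hence the functions $F$ and $\tilde F$ associated with $g_R$ and $\tg_R$ satisfy the hypothesis of Lemma \ref{lem:reeb} on $\{\frac18<|z|<8\}$, with $\epsilon=R^{-\tau}$. In particular the scattering maps are defined for large $|z|$, and the corresponding geodesics stay in $\{r\geq|z|/2\}$.

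\begin{lemma}\label{lem:compare}
Let $R$ be large and $\frac12\leq|z|\leq2$. Regard $I_{g_R}f_R$ as a function of the incoming asymptote $\ell$.
\begin{itemize}
\item[(i)] If $f\in S^{-\sigma}$ with $\sigma\geq\tau$, then
\[
\cS_{\tg_R}(\ell)-\cS_{g_R}(\ell)=\tfrac12J\,d(I_0f_R)+O(R^{-\sigma-\tau}).
\]
\item[(ii)] If $\cS_{\tg_R}(\ell)=\cS_{g_R}(\ell)$, then $|d(I_{g_R}f_R)(\ell)|\lesssim\sup_\gamma|f|_2^2$, where $\gamma$ is the $g$-geodesic with incoming asymptote $(\theta,Rz)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Phi$ be the map of Lemma \ref{lem:reeb} for $F$, defined for $\frac14<|z|<4$. Put
\[
G=(\tilde F/F)\circ\Phi=\big(1+f_R(\xi,\xi)\big)^{1/2},
\]
where $\xi$ is the unit covector along the $g_R$-geodesic. Then $\Phi^*(\alpha_0/\tilde F)=\alpha_0/G$. So $\Phi$ carries the orbits of $G$ to those of $\tilde F$, and $\cS_{\tilde F}=\cS_F\circ\cS_G$. By \eqref{eq:tangential}, Lemma \ref{lem:reeb} applies to $G$ with $q(\ell)\lesssim\sup_\gamma|f|_2$. Expanding the square root, we find
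\[
\cS_G(\ell)=\ell+\tfrac12J\,d(I_{g_R}f_R)+O\big(\textstyle\sup_\gamma|f|_2^2\big).
\]
This gives (ii), since $\cS_F$ is injective. In case (i) the last error is $O(R^{-2\sigma})$. Lemma \ref{lem:reeb}(i) gives $d\cS_F=\mathrm{Id}+O(R^{-\tau})$, and $I_{g_R}f_R=I_0f_R+O(R^{-\sigma-\tau})$ in $C^1$. These three estimates imply (i).
\end{proof}

It will be essential that the bound in (ii) involves $f$ only along $\gamma$ itself.

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Improving the decay}

\begin{lemma}\label{lem:improve}
Under the hypotheses of Theorem \ref{thm:normal}, suppose that $f\in S^{-\sigma}$ with $\sigma\geq\tau$. Then $\partial_r(rf)\in S^{-\sigma'}$ for every $\sigma'<\sigma+\tau$.
\end{lemma}

\begin{proof}
We may take $\sigma'>0$. The $\theta$-component of Lemma \ref{lem:compare}(i) gives $\nabla_zI_0f=O(|z|^{-\sigma-\tau})$. This function is a symbol of order $-\sigma$ in $z$, uniformly in $\theta$. By \eqref{eq:interp2} it is a symbol of order $-\sigma'$.

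For a linear two-plane $\Pi$ with orthonormal basis $\theta,e$, set
\[
W_\Pi=\partial_\theta^2f(e,e)-2\partial_\theta\partial_ef(\theta,e)+\partial_e^2f(\theta,\theta).
\]
Up to a constant factor this is the linearized sectional curvature. It depends only on $\Pi$ and is a quadratic form in $\theta\wedge e$. Let $x_0\perp\Pi$, with $D=|x_0|$ large. The first two terms integrate to zero along lines with direction $\theta$. Hence the Radon transform of $W_\Pi$ in the plane $x_0+\Pi$ is
\[
w(e,p)=\partial_p^2\,I_0f(\theta,x_0+pe),\qquad |\partial_p^jw|\lesssim(D+|p|)^{-1-\sigma'-j}.
\]
On this plane $W_\Pi$ and all its derivatives are integrable, so Radon's inversion formula holds:
\[
W_\Pi(x_0+y)=\frac1{4\pi^2}\int_{|e|=1}\mathrm{p.v.}\!\int_\R\frac{\partial_pw(e,p)}{y\cdot e-p}\,dp\,de .
\]
For $|y|\leq2D$ the right-hand side is $O(D^{-2-\sigma'})$.

Thus $W_\Pi(x)=O(r^{-2-\sigma'})$ whenever the component of $x$ normal to $\Pi$ has length greater than $r/2$. Since $n\geq3$, these planes form a nonempty open subset of the Grassmannian, which up to rotation is independent of $x$. The functions $\Pi\mapsto W_\Pi(x)$ lie in a fixed rotation-invariant finite-dimensional space of analytic functions. The bound therefore holds for all $\Pi$.

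Now take $x=r\theta$ and put $u(r)=f(e,e)$. Differentiating $f(x)x=0$ gives $\partial_ef(\theta,e)=-u/r$ and $\partial_e^2f(\theta,\theta)=2u/r^2$. Hence
\[
W_\Pi=u''+2(u/r)'+2u/r^2=(ru)''/r.
\]
As $f$ is tangential, this shows that $\partial_r^2(rf)=O(r^{-1-\sigma'})$. Since $\partial_r(rf)\to0$, integration gives $\partial_r(rf)=O(r^{-\sigma'})$. We conclude by \eqref{eq:interp2}, because $\sigma'<\sigma+\tau$ was arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{thm:normal}}\label{sec:normalproof}

Start with $\sigma=\tau$. If $\sigma'<1$ in Lemma \ref{lem:improve}, integration in $r$ gives $f\in S^{-\sigma'}$. After finitely many steps we may take $\sigma'>1$. Then $rf$ converges to a smooth tangential tensor $f_1(\omega)$, and $f-f_1/r\in S^{-\sigma'}$. This is (i).

For (ii), suppose that $f_1=0$. We can then continue to apply the lemma, now integrating from infinity, and obtain $f\in S^{-N}$ for every $N$.

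We next show that the full scattering maps agree. The map $\Lambda=\cS_{\tg}\circ\cS_g^{-1}$ is defined for large $|z|$, is symplectic, and preserves $\theta$. It therefore preserves the Hamiltonian fields of functions of $\theta$, which generate the translations in $z$. Hence
\begin{equation}\label{eq:translation}
\Lambda(\theta,z)-(\theta,z)\ \text{ is locally constant in }z.
\end{equation}
By Lemma \ref{lem:compare}(i) this difference tends to zero as $|z|\to\infty$. So $\cS_{\tg}=\cS_g$ for large $|z|$.

Multiply $g-\delta$ and $\tg-\delta$ by a cutoff function of $r/R_0$ that vanishes for $r\leq R_0$ and equals one for $r\geq2R_0$. We take $R_0\geq1$ large enough for Appendix \ref{app}. The metrics are now defined on $\R^n$ and are still in normal form, and the scattering maps are unchanged for large $|z|$. Let $\cT$ be the set of $g$-unit vectors $(x,v)$ with $x\neq0$ and $dr(v)=0$. Since $r^2$ is convex, $x$ is the point of the geodesic closest to the origin. We regard $I_gf$ as a function on $\cT$. We write $|I_gf|_k$ for the size of its derivatives of order at most $k$, in the metric induced on $\cT$ by the variables $(\log r,\omega,v)$.

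The variational equations along a geodesic have solutions of polynomial growth (see the proof of Lemma \ref{lem:exp}). Since $f$ decays rapidly, $I_gf$ is smooth on the unit sphere bundle, and every $|I_gf|_k$ is bounded on $\cT$ and rapidly decreasing in $r$. Put
\[
m(R)=\sup_{r\geq R}|f|.
\]
We claim that for some $R_1\geq1$,
\begin{equation}\label{eq:quadratic}
|I_gf|_4\lesssim m(r)^{3/2}\qquad\text{on }\cT\cap\{r\geq R_1\}.
\end{equation}
Fix a small $\nu>0$. By \eqref{eq:interp}, $\sup_{r\geq R}|f|_2\lesssim m(R)^{1-\nu}$. A geodesic through a point of $\cT$ at radius $R$ stays in $\{r\geq R\}$. After dilation, its incoming asymptote depends on that point with bounded derivative, by Lemma \ref{lem:reeb}(i). So at radius $R$, Lemma \ref{lem:compare}(ii) and the rapid decay of $m$ give
\[
|d(I_gf)|\lesssim R\,m(R)^{2-2\nu}\lesssim R^{-1}m(R)^{2-3\nu}.
\]
Integrating in $\log r$ from infinity, we get $|I_gf|\lesssim m(R)^{2-3\nu}$ on $\cT\cap\{r\geq R\}$. Applying \eqref{eq:interp} within this same set proves \eqref{eq:quadratic}.

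Let $M(\lambda)=\sup r^\lambda|f|$, which is finite for every $\lambda$. We apply Theorem \ref{thm:carleman} to $f$, with its indices lowered by $g$. Together with \eqref{eq:quadratic} it gives, for all large $\lambda$,
\[
M(\lambda)\leq C\lambda^C\Big(R_1^\lambda+\sup_RR^\lambda m(R)^{3/2}\Big)\leq C\lambda^C\Big(R_1^\lambda+M(2\lambda/3)^{3/2}\Big).
\]
In terms of $\varrho(\lambda)=\max\{R_1,M(\lambda)^{1/\lambda}\}$ this implies
\[
\varrho(\lambda)\leq(2C\lambda^C)^{1/\lambda}\varrho(2\lambda/3).
\]
Along a geometric sequence $\lambda_j=(3/2)^j\lambda_0$, the product of the factors on the right converges. So $\varrho(\lambda_j)\leq\varrho_*$ for some constant $\varrho_*$, and $|f|\leq(\varrho_*/r)^{\lambda_j}$ for all $j$. Thus $f=0$ for $r>\varrho_*$, which is (ii).

For (iii), apply Lemma \ref{lem:compare}(i) with $\tau\leq\sigma<1$ and $\sigma+\tau>1$. Multiplying by $R$ and letting $R\to\infty$ gives $d\,I_0(f_1/r)=0$. So $I_0(f_1/r)$ equals a constant $2c_1$ on the connected set $\{z\neq0\}$. Parametrize a great circle by arclength $\phi$, and let $u(\phi)$ be the value of $f_1$ on its unit tangent. The lines in the plane of this circle give
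\[
\int_0^\pi u(\phi_0+\phi)\sin\phi\,d\phi=2c_1\qquad\text{for all }\phi_0.
\]
Applying $\partial_{\phi_0}^2+1$ yields $u(\phi_0)+u(\phi_0+\pi)=2c_1$. Since $f_1$ is even, $u=c_1$. Hence $f_1=c_1(\delta-\omega\otimes\omega)$.

The substitution $r\mapsto r+c$ preserves the normal form. It preserves $(\omega,\eta)$, and hence the asymptotes. It changes $\tg^{-1}$ by $-2cr^{-1}(\delta-\omega\otimes\omega)+S^{-1-\tau}$. The choice $c=c_1/2$ therefore reduces (iii) to (ii). \qed

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:localproof}

Put both metrics in normal form by Proposition \ref{prop:normal}. This does not change the scattering maps, and it gives
\begin{equation}\label{eq:fE}
f=-E_{\tilde a-a}+S^{-1-\ve}.
\end{equation}
Since $E_{\tilde a-a}$ is even, so is $f_1=\lim rf$. Theorem \ref{thm:normal}(iii) now provides the isometry $\psi$, as the composition of $\Psi^{-1}$, a shift of $r$, and $\tilde\Psi$. Each of these maps preserves asymptotes and differs from the identity by an element of $S^{1/2}$ that is $O(\log r)$. The same is then true of $\psi$. \qed

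\subsection{Proof of Theorem \ref{thm:global}}

We use the following theorem of Stefanov, Uhlmann and Vasy \cite[Theorem 8.1]{SUV}. Let $(M,g)$ be compact, of dimension at least three, and let $\partial M$ be strictly convex and a level set of a strictly convex function on $M$. Let $\tg$ be a second metric on $M$ with strictly convex boundary, having the same scattering relation on $\partial M$ and the same lengths of geodesics. Then $g$ is the pullback of $\tg$ by a diffeomorphism fixing $\partial M$ pointwise.

Let $\psi$ be the isometry from Section \ref{sec:localproof}. Cutting off $\psi-\mathrm{id}$ on a large dyadic annulus gives a diffeomorphism of $\R^n$. Pull $\tg$ back by it. Then $\tg=g$ outside a compact set. Moreover, a $g$-geodesic and a $\tg$-geodesic that arrive from infinity along the same ray also leave along the same ray.

Let $M$ be a sublevel set of the convex exhaustion function that contains this compact set in its interior. By convexity, a geodesic leaving $M$ escapes and does not return. So every geodesic entering $M$ has come directly from infinity, and its outgoing ray determines its exit vector. It follows that the two metrics have the same scattering relation $\varsigma$ on $\partial M$.

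Let $L$ and $\tilde L$ be the lengths of geodesics in $M$, as functions of the inward unit vector. Let $\alpha$ be the Liouville form, which is the same for both metrics over $\partial M$. The first variation formula gives $dL=\varsigma^*\alpha-\alpha=d\tilde L$. Also $L=\tilde L$ for nearly tangent vectors, since the metrics agree near $\partial M$. The inward hemispheres are connected, so $L=\tilde L$.

The theorem quoted above gives an isometry on $M$ that fixes $\partial M$. It preserves the normal geodesics, so it is the identity near $\partial M$. We extend it by the identity. \qed

\subsection{Proof of Theorem \ref{thm:deflection}}

Let $\tilde a-a=c\delta$, and pass to normal forms. Theorem \ref{thm:normal}(i) gives $f=O(1/r)$. By \eqref{eq:Ec} and \eqref{eq:fE} this forces $c=0$, and then $f_1=0$. Theorem \ref{thm:normal}(ii) gives the conclusion of Theorem \ref{thm:local}, and shows that $\cS_{\tg}=\cS_g$ for large $|z|$.

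In the global setting the convex function rules out trapped $g$-geodesics, so $\cS_g$ is a symplectomorphism of $\cL$. If the deflection maps agree on $\cL$, then \eqref{eq:translation} holds on all of $\cL$. Since $\Lambda$ is the identity for large $|z|$, it is the identity everywhere, and Theorem \ref{thm:global} applies. \qed

\appendix

\section{A weighted estimate for the X-ray transform}\label{app}

Let $g$ be in normal form of order $\tau$ and cut off at radius $R_0$ as in Section \ref{sec:normalproof}, whose notation we retain. Then $g=\delta$ for $r\leq R_0$, and $|g-\delta|_k\leq C_kr^{-\tau}$ with constants independent of $R_0$. We fix $R_0$ sufficiently large. In particular $\operatorname{Hess}_g r^2\geq g$.

\begin{theorem}\label{thm:carleman}
Let $n\geq3$. There are $C$ and $\lambda_0$ such that
\[
\sup_{\R^n}r^{\lambda+1}|f|\leq C\lambda^C\sup_{\cT}r^\lambda|I_gf|_4
\]
for all $\lambda\geq\lambda_0$ and all tangential symmetric Schwartz two-tensors $f$ vanishing near the origin.
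\end{theorem}

The setup follows \cite{UV,SUV18,Va}. We replace the construction of a global parametrix by a compactness argument. Constants are independent of $\lambda$ unless stated otherwise.

\subsection{The rescaled geometry}

Put $x^0=\log r$. On $Z=\R\times\Sph$ we have $g=e^{2x^0}((dx^0)^2+h)$, where $h$ has bounded derivatives of all orders. Let $\bar h$ be the round metric, and set
\[
T=\lambda x^0,\qquad G_\lambda=dT^2+\lambda\bar h.
\]
Unless indicated otherwise, lengths and norms in this appendix refer to $G_\lambda$. A \emph{rescaled chart} has coordinates $(T-T_0,Y)$, where $Y=\lambda^{1/2}y$ and $y$ are normal coordinates for $\bar h$. In these charts $G_\lambda$ is uniformly smooth, and tends to the Euclidean metric as $\lambda\to\infty$. The Christoffel symbols of $g$ are
\[
\Gamma^T_{\alpha\beta}=-(h+\tfrac12\partial_0h)_{\alpha\beta},\qquad \Gamma^T_{TT},\ \Gamma^\alpha_{T\beta}=O(\lambda^{-1}),\qquad\Gamma^\alpha_{\beta\gamma}=O(\lambda^{-1/2}),
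\]
and the others vanish. Here the components of $h$ are taken in the coordinates $y$. Thus, for any centers and any $\lambda_j\to\infty$, a subsequence of the connections converges smoothly on compact subsets of $\R^n$. The limit has $\Gamma^T_{\alpha\beta}=-Q_{\alpha\beta}$, with $Q$ constant and positive definite, and no other nonzero symbols.

Let $\mathcal C$ be the cone of tangent vectors $w$ with $|dT(w)|\leq\frac12|w|$, and let $\exp$ be the exponential map of $g$.

\begin{lemma}\label{lem:exp}
For $w\in\mathcal C$ based at $x$, and $\lambda$ large, the following hold.
\begin{itemize}
\item[(i)] $r(\exp_xw)\geq(1-C/\lambda)r(x)$. Moreover, $e^{T(x)-T(\exp_xw)}\leq C_N\la w\ra^{-N}$ for $\lambda\geq\lambda(N)$.
\item[(ii)] In rescaled charts, $(\partial_w\exp)^{-1}$ and the derivatives of $(x,w)\mapsto\exp_xw$ of order at most $k$ are bounded by $C_k\la w\ra^{C_k}$.
\end{itemize}
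\end{lemma}

\begin{proof}
On $\mathcal C$, the length $|w|_g$ is comparable to $r\lambda^{-1/2}|w|$, and $|dx^0(w)|\leq|w|/(2\lambda)$. Convexity of $r^2$ gives
\[
r(\exp_xw)^2/r(x)^2\geq1+(c|w|^2-|w|)/\lambda
\]
with $c>0$. This implies (i), since $e^T=r^\lambda$ and $(1+u/\lambda)^\lambda$ increases with $\lambda$.

For (ii), suppose first that $|w|\leq c_0\lambda^{1/2}$ with $c_0$ small. In the unscaled coordinates $(x^0,y)$ the vector $w$ is then small, and $x'=\exp_xw$ satisfies
\[
x'-x=w+B(x,w)(w,w),\qquad w=x'-x+B'(x,x')(x'-x,x'-x),
\]
with $B$ and $B'$ uniformly smooth. The rescaling matrix has norm $\lambda$ and its inverse has norm $\lambda^{-1/2}$. Both identities therefore keep their form, with uniformly smooth coefficients, in the rescaled chart. This gives (ii).

Suppose next that $|w|\geq c_0\lambda^{1/2}$. Then powers of $\lambda$ and of $r(\exp_xw)/r(x)$ are bounded by powers of $\la w\ra$. So we may dilate to $r(x)=1$ and use Cartesian coordinates. Along the unit-speed geodesic, $r$ is comparable to $1+t$, and $\partial^\alpha\Gamma=O((1+t)^{-1-|\alpha|})$. For a variation field $X$, the linear system satisfied by $(X/(1+t),\dot X)$ has coefficients $O(1/(1+t))$. Gronwall's inequality and induction give polynomial bounds for variations of every order. Finally, $\int_0^\infty t\,|\mathrm{Rm}|_g\,dt\lesssim R_0^{-\tau}$ is small. So Jacobi fields with $X(0)=0$ satisfy $|X(t)|_g\geq\frac t2|X'(0)|_g$, which bounds $(\partial_w\exp)^{-1}$.
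\end{proof}

\subsection{An a priori estimate}

Let $d^s$ be the symmetrized $g$-covariant derivative on one-forms. Put $D=e^Td^se^{-T}$, and let $D^*$ be its formal adjoint with respect to $G_\lambda$. Both have uniformly smooth coefficients in rescaled charts. For a symmetric two-tensor $u$ and a unit vector $v\in\mathcal C$ at $x$, define
\[
\cI u(x,v)=\int_\R e^{T(x)-T(\gamma(s))}u(\dot\gamma,\dot\gamma)\,ds,\qquad\gamma(s)=\exp_x(sv).
\]
Write $C_b^\infty$ for the tensors on $Z$ that are bounded with all their derivatives. By Lemma \ref{lem:exp}, for large $\lambda$ the integral converges when $u\in C_b^\infty$. For $V\in C_b^\infty$ the integrand of $\cI DV$ is the derivative of a decaying function, so $\cI DV=0$.

\begin{proposition}\label{prop:apriori}
For all large $\lambda$ and all $u\in C_b^\infty$,
\[
\|u\|_{C^2}\lesssim\|\cI u\|_{C^4}+\|D^*u\|_{C^2}.
\]
\end{proposition}

\begin{proof}
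We first prove that
\begin{equation}\label{eq:schauder}
\|u\|_{C^{2,1/2}}\lesssim\|\cI u\|_{C^4}+\|D^*u\|_{C^2}+\|u\|_{C^0}.
\end{equation}
Choose an even $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi\geq0$ and $\chi(0)>0$, and set
\begin{align*}
Nu(x)&=\frac12\int_{|v|=1}\chi(dT(v))\,\cI u(x,v)\,v\otimes v\,dv\\
&=\int_{T_xZ}\chi\Big(\frac{dT(w)}{|w|}\Big)e^{T(x)-T(\exp_xw)}\,u(\dot w,\dot w)\,\frac{w\otimes w}{|w|^{n+3}}\,dw.
\end{align*}
Here $\dot w=(\partial_w\exp)w$, and $u$ is evaluated at $\exp_xw$. Using a fixed cutoff in $|w|$, write $N=N_0+N_1$, where $N_0$ is the contribution of small $|w|$.

The vector fields $\partial_{x^i}-\big((\partial_w\exp)^{-1}\partial_{x^i}\exp\big)\cdot\partial_w$ annihilate every function of $\exp_xw$. Hence, after integrating by parts in $w$, we can differentiate $N_1u$ in $x$ without differentiating $u$. The resulting factors grow polynomially in $w$ by Lemma \ref{lem:exp}(ii), and are absorbed by the weight by Lemma \ref{lem:exp}(i). So $\|N_1u\|_{C^4}\lesssim\|u\|_{C^0}$ for large $\lambda$.

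In a rescaled chart, the kernel of $N_0$ is $|x'-x|^{1-n}$ times a uniformly smooth function of $x$ and the polar coordinates of $x'-x$, supported near the diagonal. As in \cite{SU04}, $N_0$ is thus a classical pseudodifferential operator of order $-1$, with uniformly bounded seminorms. Its principal symbol at a covector $k$ is
\[
A\longmapsto\frac{\pi}{|k|}\int_{|v|=1,\ k(v)=0}\chi(dT(v))\,A(v,v)\,v\otimes v\,dv.
\]
Since $n\geq3$, some unit vector $v$ has $k(v)=dT(v)=0$. A tensor $A$ in the kernel of the symbol therefore vanishes, as a quadratic form, on an open subset of $\ker k$. Hence $A$ is the symmetric product of $k$ with a covector. The principal symbol of $D^*$ is contraction with $k$, up to a constant factor, and it is injective on such products. So the pair $(N_0,D^*)$ is overdetermined elliptic, uniformly in $\lambda$ and in the chart. A local left parametrix and the H\"older bounds for pseudodifferential operators \cite[Chapter 2]{Ta} now give \eqref{eq:schauder}.

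It remains to remove the last term. If this is impossible, there are $\lambda_j\to\infty$ and $u_j$ with
\[
\|u_j\|_{C^0}=1,\qquad\|\cI u_j\|_{C^4}+\|D^*u_j\|_{C^2}\to0.
\]
Center rescaled charts at points where $|u_j|\geq\frac12$. By \eqref{eq:schauder}, a subsequence converges in $C^2_{\mathrm{loc}}$ to a bounded tensor $u\neq0$ on $\R^n$. We may also assume that the connections converge to the model with some matrix $Q$. Denote the limit of $D$ by $D_Q$. Then $D_Q^*u=0$. By Lemma \ref{lem:exp} and dominated convergence,
\[
\int_\R e^{-Q(e,e)s^2/2}\,u_{x+\gamma_e(s)}(\dot\gamma_e,\dot\gamma_e)\,ds=0,\qquad\gamma_e(s)=\big(\tfrac12Q(e,e)s^2,\ se\big),
\]
for all $x\in\R^n$ and all unit vectors $e\in\R^{n-1}$.

These equations are translation invariant. On the Fourier side they read $D_Q(k)^*\hat u=0$ and $M_e(k)\hat u=0$, with smooth multipliers, and $M_e(k)D_Q(k)=0$. Fix $k=(k_0,k')\in\R^n$, and let $A$ be a tensor annihilated by all these multipliers at $k$. We have
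\[
(D_Q(k)V)_{TT}=(ik_0-1)V_T,\qquad 2(D_Q(k)V)_{T\alpha}=(ik_0-1)V_\alpha+ik_\alpha V_T.
\]
So we can write $A=A'+D_Q(k)V$, where $A'$ has no $T$-components. Then
\[
0=M_e(k)A'=A'(e,e)\int_\R e^{(ik_0-1)Q(e,e)s^2/2+isk'\cdot e}\,ds.
\]
This Gaussian integral is nonzero, so $A'=0$. Thus $A$ lies both in the range of $D_Q(k)$ and in the kernel of its adjoint, and $A=0$.

Finitely many of the multipliers are therefore jointly injective at $k$, and they have a smooth left inverse near $k$. Hence $\hat u$ vanishes near every $k$, contradicting $u\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:carleman}}

Fix a large $\lambda$ and put $u_0=e^Tf$. This tensor and all its derivatives are bounded and square integrable. For $0<\mu<1$, the Riesz representation theorem gives a solution of
\[
(D^*D+\mu)V=D^*u_0\qquad\text{with}\qquad\|DV\|_{L^2}^2+\mu\|V\|_{L^2}^2\leq\|u_0\|_{L^2}^2.
\]
The operator $D^*D$ is uniformly elliptic, so interior estimates on unit balls give $V\in C_b^\infty$. The same estimates applied to $\mu V$, whose $L^2$ norm is $O(\mu^{1/2})$, show that $\|\mu V\|_{C^2}\to0$ as $\mu\to0$. The tensor $u=u_0-DV$ satisfies $D^*u=\mu V$ and $\cI u=\cI u_0$. By Proposition \ref{prop:apriori},
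\begin{equation}\label{eq:ubound}
\limsup_{\mu\to0}\|u\|_{C^2}\lesssim\|\cI u_0\|_{C^4}.
\end{equation}

Put $U=e^{-T}V$ and $\varphi=e^{-T}u$, so that $f=\varphi+d^sU$. We return to the coordinates $(x^0,y)$. The components of $\varphi$ and their first two derivatives are bounded by $C\lambda^Cr^{-\lambda}\|u\|_{C^2}$. Since $f$ is tangential,
\[
\partial_0U_0-U_0=-\varphi_{00},\qquad\partial_0U_\alpha-2\Gamma^\beta_{0\alpha}U_\beta=-2\varphi_{0\alpha}-\partial_\alpha U_0.
\]
The coefficients are bounded with all derivatives, and $U$ and its derivatives are $O(r^{-\lambda})$. For large $\lambda$ we may therefore integrate these equations from $x^0=+\infty$. This gives a bound of the same form for $U_0$ with two $y$-derivatives, and then for $U_\alpha$ with one $y$-derivative. These quantities control $f_{\alpha\beta}=\varphi_{\alpha\beta}+(d^sU)_{\alpha\beta}$. In terms of the Euclidean norm of $f$, we have shown that
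\begin{equation}\label{eq:fbound}
\sup r^{\lambda+2}|f|\leq C\lambda^C\|u\|_{C^2}.
\end{equation}

Finally, $\cI u_0(x,v)=r(x)^\lambda|v|_g\,I_gf(\pi(x,v))$, where $\pi(x,v)\in\cT$ is the unit velocity at the point of the geodesic closest to the origin. Since $r^2$ is uniformly convex, the implicit function theorem shows that $\pi$ has bounded derivatives as a function of $(\log r,\omega,v/|v|_g)$. By Lemma \ref{lem:exp}(i), $r(x)^{\lambda+1}\lesssim r(\pi(x,v))^{\lambda+1}$. Hence
\[
\|\cI u_0\|_{C^4}\leq C\lambda^C\sup_\cT r^{\lambda+1}|I_gf|_4.
\]
Together with \eqref{eq:ubound} and \eqref{eq:fbound}, this is the asserted estimate with $\lambda+1$ in place of $\lambda$. \qed

\end{document}
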